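\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bp}{\mathbf p}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bxi}{\boldsymbol\xi}
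\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Optimal prime-producing sieves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11N05, 11N35}

\begin{abstract}
We determine the best upper and lower bounds for $\sum_p a_p$ that follow from Type I and Type II estimates for a non-negative sequence $(a_n)$. For every Type I level $\gamma\ge\frac12$ and every Type II range, the optimal constants of Ford and Maynard are limits of explicit finite linear programs, which concern the probability that a random permutation is a single cycle. Sieves and counterexamples always match. The constants are computable, and they are continuous outside a locally finite set of rational planes.

We also determine the optimal constants for any finite collection of multilinear estimates, with or without smooth variables, that compare $a_n$ with $1$ on open ranges.
\end{abstract}

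\maketitle

\section{Introduction}

Most proofs that a given set contains primes have two halves. First one estimates certain linear and bilinear sums over the set. Then a sieve converts these estimates into bounds for the number of primes. This paper determines how much the second half can achieve.

Write $n\sim x$ for $x/2<n\le x$. Let $(a_n)$ be a non-negative sequence supported on $n\sim x$, let $(b_n)$ be a well-understood model for it, and put $w_n=a_n-b_n$. Given $P=(\gamma,\theta,\nu)$ and a large constant $B$, the two standard hypotheses are the following.
\begin{itemize}
\item (Type I) We have
\begin{equation}\label{I}
\sum_{m\le x^\gamma}\tau(m)^B\max_{\text{intervals }I}\Big|\sum_{n\in I}w_{mn}\Big|\le\frac{x}{(\log x)^B}.\tag{I}
\end{equation}
\item (Type II) Whenever $|\xi_m|\le\tau(m)^B$ and $|\kappa_n|\le\tau(n)^B$, we have
\begin{equation}\label{II}
\Big|\sum_{(x/2)^\theta<m\le x^{\theta+\nu}}\ \sum_n\xi_m\kappa_nw_{mn}\Big|\le\frac{x}{(\log x)^B}.\tag{II}
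\end{equation}
\end{itemize}
Ford and Maynard \cite{FM} introduced the best constants $C^\pm(P)$ for which these hypotheses imply
\[
(C^-(P)+o(1))\sum_pb_p\le\sum_pa_p\le(C^+(P)+o(1))\sum_pb_p .
\]
We recall their definition in Section \ref{sec:setup}. The estimates produce primes when $C^-(P)>0$, and an asymptotic formula when $C^\pm(P)=1$. Our main result is a formula for $C^\pm(P)$ that holds for all parameters with $\gamma\ge\frac12$, including those at which the constants jump.

\subsection{Earlier work}
With enough information, the identities of Linnik \cite{Linnik}, Vaughan and Heath-Brown \cite{HB82} give an asymptotic formula. With no Type II information, Selberg's parity examples show that there need be no primes. Between these extremes the usual tool is Harman's sieve \cite{Harman}, which gives bounds but no way to tell whether they can be improved. See \cite{ICM} for a survey.

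The closest work to ours is \cite{FM}. Ford and Maynard found all $P$ with $C^\pm(P)=1$, proved that $C^-(P)=0$ when $\nu$ is small in terms of $\gamma$, and discovered that $C^\pm$ have discontinuities. They gave a general sieve and a general construction of examples. By matching the two, they evaluated $C^-$ on two line segments:
\[
(1-\theta,\theta,1-3\theta)\quad(\tfrac14<\theta\le\tfrac27),\qquad\qquad(\tfrac12,0,\nu)\quad(\tfrac15\le\nu<\tfrac13).
\]
They conjectured that $C^\pm(P)$ is determined by examples for which \eqref{II} holds trivially \cite[\S6]{FM}, and they expected their sieve to be optimal whenever $\gamma=1-\theta$ \cite[\S7]{FM}. They also asked for a theory that includes the other estimates used in practice \cite[\S4.6]{FM}. We prove the first two statements and give such a theory.

The view of a sieve as a linear program goes back to Selberg \cite{Selberg}; see also \cite[\S4]{HBlect}. The dictionary between functions of factorization type and class functions on symmetric groups is familiar from function fields \cite{Rodgers}.

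\section{Main Results}\label{sec:main}

Throughout, $P=(\gamma,\theta,\nu)$ lies in
\[
\cQ=\{\tfrac12\le\gamma<1,\quad0\le\theta<\tfrac12,\quad0<\nu<1-\theta\}.
\]
For $\gamma<\frac12$ one has $C^-(P)=0$ unless the Type II range extends the Type I range \cite[Theorem 4.16]{FM}.

\subsection{The optimal constants}
A \emph{shape} is a vector $\bu=(u_1,\dots,u_k)$ of positive reals, its \emph{parts}, with sum $1$. The number and order of the parts are arbitrary. Let $\cX$ be the set of shapes, and let $\cX_\eta$ be the set of shapes with all parts greater than $\eta$. The shape of $n=p_1\cdots p_k$ is $\bv(n)=(\log p_i/\log n)_{i\le k}$, so primes have the shape $\bp=(1)$. We write $[k]=\{1,\dots,k\}$.

\begin{defn}[The regions $\cR(P)$ and $\cR^*(P)$]
As in \cite{FM}, $\cR(P)$ is the set of shapes with all parts less than $1-\gamma$ and no proper non-empty subsum in $[\theta,\theta+\nu]$. If $\theta=0$, let $\cR^*(P)=\cR(P)$. If $\theta>0$, let $\cR^*(P)$ be the set of $\bu\in\cX_\nu$ such that, with $c=1-\gamma$,
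\begin{equation}\label{star}
\sum_{i\in I}\min(u_i,c)>\theta+\nu\quad\text{or}\quad\sum_{i\notin I}\min(u_i,c)>1-\theta\qquad\text{for every }I\subseteq[k].
\end{equation}
\end{defn}

Let $\lambda=(\lambda_1,\dots,\lambda_k)$ be a partition of $N$. For a permutation of $[N]$, let $F_\lambda$ be the number of ordered partitions of $[N]$ into invariant sets of sizes $\lambda_1,\dots,\lambda_k$. Under the uniform distribution $F_\lambda$ has mean $1$, and an $N$-cycle has probability $1/N$.

\begin{defn}[The finite programs]
For $\cR\subseteq\cX$, let $L_N^-(\cR)$ and $L_N^+(\cR)$ be the minimum and maximum of
\[
N\cdot\mathbb P(\text{the permutation is an $N$-cycle})
\]
over all probability distributions on the permutations of $[N]$ such that $\mathbb E\,F_\lambda=1$ whenever $\lambda/N\notin\cR$.
\end{defn}

\begin{thm}[Optimal constants]\label{thm:main}
For every $P\in\cQ$,
\[
C^\pm(P)=\lim_{N\to\infty}L_N^\pm(\cR^*(P)).
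\]
\end{thm}

Theorem \ref{thm:duality} below gives two further expressions for this limit, one as an optimum over sieves and one as an optimum over constructions.

\subsection{Optimal constructions and sieves}

\begin{thm}[Extremal sequences and sieves]\label{thm:extremal}
Let $P\in\cQ$.
\begin{itemize}
\item[(a)] Each of $C^\pm(P)$ is approached arbitrarily closely by bounded sequences $(a_n),(b_n)$ with the following properties: $w_n=0$ whenever $n$ has a divisor in $((x/2)^\theta,x^{\theta+\nu}]$, and the left side of \eqref{I} is $O_B(x^{1-c})$ for some $c>0$ depending on the accuracy.
\item[(b)] Suppose that $\theta=0$ or $\gamma=1-\theta$. Then we may take $b_n=1$ in (a). If $\cR(P)\ne\emptyset$, the best bounds given by the sieve of \cite[Theorem 7.3]{FM} are exactly $C^\pm(P)$, a negative lower bound being replaced by $0$.
\end{itemize}
\end{thm}

Part (b) applies to all eight sets of parameters that Ford and Maynard collect from the literature \cite[Table 1]{FM}.

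\subsection{Continuity and computability}
A \emph{polytope} is a bounded set defined by finitely many linear inequalities, strict or not. It may have empty interior.

\begin{thm}[Piecewise continuity]\label{thm:continuity}
For each rational $\nu_0>0$, the set $\{P\in\cQ:\nu>\nu_0\}$ can be partitioned into finitely many rational polytopes such that the restrictions of $C^\pm$ to each are continuous. In particular, the discontinuities in this set lie on finitely many rational planes.
\end{thm}

Duke, Friedlander and Iwaniec \cite{DFI} asked how short a Type II range $[0,\nu]$ can be if it is to produce primes at level $\frac12$. In the present notation the threshold is
\[
\nu^*=\inf\{\nu:C^-(\tfrac12,0,\nu)>0\},
\]
and $0.1616\le\nu^*\le0.1663$ by \cite[Theorem 2.7]{FM}.

\begin{thm}[Computability]\label{thm:compute}
There is an algorithm which, given rational $P\in\cQ$ and $\eps>0$, computes $C^\pm(P)$ with error at most $\eps$. The number $\nu^*$ is also computable to any prescribed accuracy.
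\end{thm}

We do not obtain a rate of convergence in Theorem \ref{thm:main}, or new digits of $\nu^*$.

\subsection{General arithmetic information}\label{sec:general-statement}
Work on primes in short intervals and progressions, such as \cite{BHP,Zhang}, also uses estimates with three or more variables, some of which have constant coefficients. The next definitions include all of these.

A \emph{range} is a triple $(q,S,T)$, where $q\ge2$, $S\subsetneq[q]$ lists the smooth variables, and $T$ is a subset of $\Delta_q=\{\mathbf t\in[0,1]^q:\sum t_i=1\}$. It \emph{covers} a shape if the parts can be distributed into $q$ groups, possibly empty, so that the vector of group sums lies in $T$ and each group indexed by $S$ has at most one part.

Let $\cI$ be a finite list of ranges with each $T$ open in $\Delta_q$. We assume that one of them covers $\bp$, as any Type I range does. Consider a family of non-negative sequences $(a_n)_{n\sim x}$, with $x$ in an unbounded set. It \emph{satisfies} $\cI$ if $\sum_{e\ge2}\sum_pa_{p^e}=o(x/\log x)$ and if, for each $(q,S,T)\in\cI$, each compact $K\subset T$ and each $B$,
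\begin{equation}\label{III}
\sum_{n_1\cdots n_q\sim x}\alpha_1(n_1)\cdots\alpha_q(n_q)\,(a_{n_1\cdots n_q}-1)\ll_{K,B}\frac{x}{(\log x)^B}.\tag{III}
\end{equation}
Here the $\alpha_i$ are any sequences with $|\alpha_i|\le\tau^B$, supported on $[N_i,2N_i)$ with $N_i\ge1$, such that $(\log N_i/\log(N_1\cdots N_q))_i\in K$ and $\alpha_i$ is the indicator function of an interval for $i\in S$. Let $c^-(\cI)$ be the infimum of the lower limit of $\sum_pa_p/\sum_{p\sim x}1$ over such families, and let $c^+(\cI)$ be the supremum of the upper limit.

A \emph{core} $\cK$ of $\cI$ is obtained by replacing each $T$ by a finite union of compact polytopes inside $T$, in such a way that $\bp$ is still covered. Let $\cR(\cK)$ be the set of shapes that $\cK$ does not cover. Put
\[
L^\pm(\cR)=\lim_{\eta\to0}\lim_{N\to\infty}L^\pm_N(\cR\cap\cX_\eta).
\]
We shall see that these limits exist for all the regions that we use.

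\begin{thm}[Arbitrary multilinear estimates]\label{thm:general}
For every $\cI$ as above,
\[
c^-(\cI)=\sup_{\cK}L^-(\cR(\cK)),\qquad c^+(\cI)=\inf_{\cK}L^+(\cR(\cK)).
\]
In particular, $\cI$ implies an asymptotic formula if some core covers every shape. It does not if some shape remains uncovered when each $T$ is replaced by its closure.
\end{thm}

The definition of $C^\pm(P)$ leaves $b_n$ essentially unrestricted on integers with a prime factor below $n^\nu$. Let $D^\pm(P)$ be the constants obtained when only $b_n=1$ is allowed. By Theorem \ref{thm:extremal}, $D^\pm(P)=C^\pm(P)$ if $\theta=0$ or $\gamma=1-\theta$. For other parameters we determine $D^\pm$ except at its discontinuities. Write $P_\eps=(\gamma-\eps,\theta+\eps,\nu-2\eps)$.

\begin{cor}[The model $b_n=1$]\label{cor:one}
For $P\in\cQ$ and $0<\eps<\nu/2$, the constant $D^\pm(P)$ lies between $L^\pm(\cR(P_\eps))$ and $L^\pm(\cR(P))$. Hence $D^\pm(P)=L^\pm(\cR(P))$ at every interior point of $\cQ$ at which $D^\pm$ is continuous.
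\end{cor}

\section{Outline}

For squarefree $n$, every function $H$ of the shape of $n$ has a unique expansion in divisor sums,
\[
H(\bv(n))=\sum_k\frac1{k!}\sum_{\substack{n=n_1\cdots n_k\\ n_i>1}}g\Big(\frac{\log n_1}{\log n},\dots,\frac{\log n_k}{\log n}\Big).
\]
We write $g=MH$. When $H$ detects primes, this is Linnik's identity. The transform $M$ does not depend on the available information. Each of \eqref{I}, \eqref{II} and \eqref{III} merely says that the terms of this expansion with certain shapes can be summed against $w_n$. If $\cR$ is the set of the remaining shapes, we should therefore look for a minorant $H$ of the primes whose transform vanishes on $\cR$. Dually, the adjoint of $M$ turns a function on $\cR$ into a sequence $(w_n)$ that satisfies all the estimates. Three difficulties have to be overcome.

First, abstract duality supplies a sieve that is only a measure. We need one that is valid at every point, because $a_n$ may concentrate on a thin set next to the boundary of $\cR$. We cannot make room by moving the boundary, since the constants are discontinuous. Instead we smooth $g$ in a different direction for each cell of a hyperplane arrangement, and take the minimum of the results.

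Second, small prime factors make the problem infinite dimensional. For $C^\pm(P)$ we remove them by Legendre's identity in all variables at once, which leads to $\cR^*(P)$. To show that nothing is lost, we use a form of Newton's identities to shorten all the large parts of a shape simultaneously.

Third, general information need not contain a Type II range, and then the primes below $x^\eta$ must be removed by the fundamental lemma. Its error is multiplied by the norm of an unknown optimal sieve. We show that this norm is only exponential in $1/\eta$, while the error decays faster than exponentially.

\subsection{Schematic of the paper}
Section \ref{sec:setup} contains definitions, and Section \ref{sec:duality} proves the duality theorem. Sections \ref{sec:constructions} and \ref{sec:sieving} transfer its two sides to the integers, which proves Theorems \ref{thm:main} and \ref{thm:extremal}. Theorems \ref{thm:continuity} and \ref{thm:compute} are proved in Section \ref{sec:continuity}, and Theorem \ref{thm:general} and Corollary \ref{cor:one} in Section \ref{sec:general}.

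\section{Technical setup}\label{sec:setup}

\subsection{Notation for shapes}
Functions and sets of shapes are symmetric in the parts, except that polytopes and convex sets consist of ordered vectors. We give $\cX$ the topology of a disjoint union over the number of parts. Thus every function in $C_c(\cX)$, the space of continuous real functions of compact support, is supported in some $\cX_\eta$. A \emph{step function} is a finite linear combination of indicator functions of polytopes. The least and greatest prime factors of $n$ are $P^-(n)$ and $P^+(n)$.

On shapes with $k$ parts put
\[
d\bu=\frac{du_1\cdots du_{k-1}}{k!},\qquad d\beta=\frac{d\bu}{u_1\cdots u_k}.
\]
Integrals include a sum over $k$, and $\bp$ has mass $1$. By the prime number theorem, a step function $h$ supported on $\cX_\eta$ satisfies
\begin{equation}\label{pnt}
\sum_{n\sim x}h(\bv(n))=\Big(\int h\,d\beta+o(1)\Big)\frac{x}{2\log x}.
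\end{equation}

For $D\subseteq[k]$ let $u_D=\sum_{i\in D}u_i$. A set partition $\pi$ of $[k]$ gives the \emph{coagulation} $\bu_\pi=(u_D)_{D\in\pi}$, with the blocks ordered by their least elements. Let $\cC(\cR)$ be the set of coagulations of elements of $\cR$. Note that $\cC(\cX_\eta)=\cX_\eta$, and that the inverse image of a null set under $\bu\mapsto\bu_\pi$ is null.

\subsection{The transform}
Let $\mu(\pi)=\prod_{D\in\pi}(-1)^{|D|-1}(|D|-1)!$, and define
\[
Zg(\bu)=\sum_\pi g(\bu_\pi),\qquad MH(\bu)=\sum_\pi\mu(\pi)H(\bu_\pi).
\]
By M\"obius inversion on the lattice of set partitions \cite[Example 3.10.4]{Stanley}, $Z$ and $M$ are mutually inverse, on $\cX$ and on each $\cX_\eta$. In particular $\sum_\pi\mu(\pi)=0$ when $k\ge2$. (This is the change of basis between power sums and monomial symmetric functions \cite{Doubilet}.)

Counting set partitions by the sizes of their blocks gives, for any weights $c(j)$,
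\begin{equation}\label{count}
\int F(\bz)\sum_\pi h(\bz_\pi)\prod_{D\in\pi}c(|D|)\,d\bz
=\int h(\bu)\sum_{j_1,\dots,j_k\ge1}\prod_{i=1}^k\frac{c(j_i)}{j_i!}\Big(\int F(\by_1,\dots,\by_k)\Big)d\bu .
\end{equation}
The inner integral is over ordered vectors $\by_i\in\RR_{>0}^{j_i}$ with sum $u_i$, with respect to Lebesgue measure in $j_i-1$ of the coordinates. It follows that $Z$ and $M$ are bounded on $L^1(\cX_\eta)$. For $\sigma\in C_c(\cX)$ define
\begin{equation}\label{fdef}
f_\sigma(\bu)=u_1\cdots u_k\sum_{j_1,\dots,j_k\ge1}\prod_{i=1}^k\frac{(-1)^{j_i-1}}{j_i}\int\sigma(\by_1,\dots,\by_k).
\end{equation}
Then $f_\sigma$ is continuous and supported on $\cC(\supp\sigma)$, and \eqref{count} gives
\begin{equation}\label{adjoint}
\int f_\sigma H\,d\beta=\int\sigma\cdot MH\,d\bu .
\end{equation}

\subsection{Definition of $C^\pm(P)$}
Following \cite[\S4]{FM}, let $\Psi(P;B,\varpi,x)$ be the set of pairs of non-negative sequences $(a_n),(b_n)$, supported on $n\sim x$, that satisfy \eqref{I}, \eqref{II} and the following conditions.
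\begin{itemize}
\item[(w)] $\sum_n|w_n|\tau(n)\le x(\log x)^\varpi$, and $w_n\ge-x^{\nu/10}$ for all $n$.
\item[(b.1)] $\sum_pb_p\ge x(\log x)^{-\varpi}$.
\item[(b.2)] Let $k\ge2$, let $T$ be a convex subset of $\{\bu\in\cC(\cR(P)):\nu\le u_1\le\dots\le u_k\}$, and let $h:T\to[-1,1]$ have Lipschitz constant at most $1$. Then, identifying $T$ with a set of shapes,
\[
\Big|\sum_{\bv(n)\in T}b_nh(\bv(n))-\Big(\sum_pb_p\Big)\int_Th\,d\beta\Big|\le\frac1B\sum_pb_p .
\]
\end{itemize}
Then $C^-(P)$ is the supremum of the numbers $C$ with this property: for every $\varpi>1$ there is a $B$ such that $\sum_pa_p\ge C\sum_pb_p$ on $\Psi(P;B,\varpi,x)$ for all large $x$. The constant $C^+(P)$ is the corresponding infimum for the reverse inequality. The sequence $b_n=1$ satisfies (b.1) and (b.2) for large $x$ \cite[Lemma 4.6]{FM}.

We treat both bounds together by fixing a sign $s\in\{1,-1\}$ and bounding $s\sum_pa_p$ from below. Accordingly we write $C_1=C^-$ and $C_{-1}=-C^+$, and define $L_{N,s}$, $L_s$, $c_s$ and $D_s$ in the same way. Let $\phi=s\one_{\{\bp\}}$.

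\section{Duality}\label{sec:duality}

For an open set $\cR\subseteq\cX$, define
\[
V_s(\cR)=\inf\{s(1+f_\sigma(\bp)):\ \sigma\in C_c(\cR),\ f_\sigma\ge-1\}.
\]
This decreases as $\cR$ grows, and $V_s(\cR)=\lim_{\eta\to0}V_s(\cR\cap\cX_\eta)$. Multiplying $\sigma$ by a constant just below $1$, we may always assume that $\min f_\sigma>-1$.

Suppose that $f_\sigma\ge-1$, that $H\le\phi$ is integrable, and that $MH=0$ almost everywhere on $\supp\sigma$. Then \eqref{adjoint} gives
\begin{equation}\label{weak}
\int H\,d\beta=\int H(1+f_\sigma)\,d\beta\le s(1+f_\sigma(\bp)).
\end{equation}
This is the analogue of \cite[Theorem 7.4]{FM}. Our aim is to show that there is no gap between the two sides.

\begin{defn}[Polyhedral regions and sieves]
Let $0<\eta<1$. A set $\cR\subseteq\cX_\eta\setminus\{\bp\}$ is a \emph{polyhedral region} if, for each $k$, there are finitely many \emph{defining systems}, each a finite set of strict linear inequalities, such that a $k$-part shape in $\cX_\eta$ lies in $\cR$ exactly when it satisfies one of them. A \emph{sieve} for $\cR$ is a step function $H$, vanishing outside $\cX_\eta$, such that $H\le\phi$ everywhere and $MH=0$ everywhere on $\cR$.
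\end{defn}

The sets $\cR^*(P)$ (with $\eta=\nu$), $\cR(P)\cap\cX_\eta$ and $\cR(\cK)\cap\cX_\eta$ are polyhedral regions. Here $\bp\notin\cR^*(P)$ because $\gamma>\theta$. The function $-\one_{\cX_\eta}$ is always a sieve, so
\begin{equation}\label{finite}
V_s(\cR)\ge-\beta(\cX_\eta)\ge-e^{1/\eta}.
\end{equation}

\begin{thm}[Duality]\label{thm:duality}
For every polyhedral region $\cR$,
\[
V_s(\cR)=\sup_H\int H\,d\beta=\lim_{N\to\infty}L_{N,s}(\cR),
\]
where $H$ runs over the sieves for $\cR$ that vanish outside $\cC(\cR)\cup\{\bp\}$.
\end{thm}

In particular, $L_s=V_s$ for $\cR(P)$ and for $\cR(\cK)$. We first find an optimal $H$ that is merely integrable. For later use we allow positivity to be imposed on a smaller set.

\begin{lem}\label{lem:L1}
Let $0<\eta\le\nu<1$ and let $\cR\subseteq\cX_\eta$ be open. Suppose that
\[
U=\inf\{s(1+f_\sigma(\bp)):\ \sigma\in C_c(\cR),\ f_\sigma\ge-1\text{ on }\cX_\nu\}
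\]
is finite. Then there is an integrable function $H\le\phi$, vanishing outside $\cX_\nu$, such that $MH=0$ almost everywhere on $\cR$ and $\int H\,d\beta\ge U$.
\end{lem}

\begin{proof}
Let $K$ be the closure of $\cX_\nu$, which is compact. Consider the pairs $(t,F)\in\RR\times C(K)$ such that, for some $\sigma\in C_c(\cR)$, we have $t>s(1+f_\sigma(\bp))$ and $F<1+f_\sigma$ on $K$. They form an open convex set that does not contain $(U,0)$. By the Hahn--Banach and Riesz theorems, there are $\lambda\in\RR$ and a finite signed measure $m$ on $K$ such that $\lambda t-\int F\,dm>\lambda U$ on this set. Since $F$ may be decreased, $m\ge0$. Since $(t,0)$ belongs to the set for large $t$, we have $\lambda>0$, and we may take $\lambda=1$. Thus
\[
s(1+f_\sigma(\bp))-\int(1+f_\sigma)\,dm\ge U\qquad(\sigma\in C_c(\cR)).
\]
By linearity in $\sigma$, this forces $sf_\sigma(\bp)=\int f_\sigma\,dm$ and $s-m(K)\ge U$.

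Write $m=m_0\beta+m_1$, where $m_1$ is carried by a null set $E$. Let $H=\phi-m_0$ on $\cX_\nu$ and $H=0$ elsewhere. Then $\int H\,d\beta\ge U$, and \eqref{adjoint} gives
\[
\int\sigma\cdot MH\,d\bu=\int f_\sigma\,dm_1\qquad(\sigma\in C_c(\cR)).
\]
By \eqref{fdef}, the right side is the integral of $\sigma$ against a measure carried by the shapes that have a coagulation in $E$. These form a null set. The measure on the left is absolutely continuous, so both vanish on $\cR$.
\end{proof}

Now let $\cR$ be a polyhedral region. For each $k$, substitute each coagulation $\bu_\pi$ of a $k$-part shape into each defining system. This gives a finite list $\cA_k$ of strict inequalities in $\bu$. For $\Gamma\subseteq\cA_k$, let $U_\Gamma$ be the open convex set of $k$-part shapes in $\cX_\eta$ that satisfy every inequality in $\Gamma$. Let $\Pi_\Gamma$ be the set of those $\pi$ for which $\Gamma$ contains no complete defining system for $\bu_\pi$. Then:
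\begin{itemize}
\item[(i)] if $\bu\in U_\Gamma$ and $\pi\notin\Pi_\Gamma$, then $\bu_\pi\in\cR$;
\item[(ii)] if $\Gamma$ consists of all the inequalities satisfied by $\bu\in\cX_\eta$, then $\Pi_\Gamma=\{\pi:\bu_\pi\notin\cR\}$.
\end{itemize}
For a function $G$ on $\cX$, put $H_G=\one_{\cX_\eta}\,Z(G\one_{\cX\setminus\cR})$. Then $MH_G=0$ on $\cR$.

\begin{lem}[Regularization]\label{lem:regular}
For every $\delta>0$ there is a continuous function $G$ on $\cX$ such that $\int H_G\,d\beta>V_s(\cR)-\delta$ and, for every $\Gamma$,
\begin{equation}\label{cell}
\sum_{\pi\in\Pi_\Gamma}G(\bu_\pi)<\phi(\bu)\qquad(\bu\in\overline{U_\Gamma}).
\end{equation}
In particular $H_G\le\phi$, by \textup{(ii)}.
\end{lem}

\begin{proof}
Take $H$ from Lemma \ref{lem:L1} with $\nu=\eta$, as \eqref{finite} allows. Let $g=MH$ on $\cX_\eta\setminus\cR$ and $g=0$ elsewhere. Then $g$ is integrable and $Zg=H$ almost everywhere on $\cX_\eta$. By (i),
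\begin{equation}\label{ae}
\sum_{\pi\in\Pi_\Gamma}g(\bu_\pi)\le\phi(\bu)\qquad\text{for almost all }\bu\in U_\Gamma .
\end{equation}
Suppose that $U_\Gamma\ne\emptyset$, that $\pi\in\Pi_\Gamma$ has $j$ blocks, and that $0<t<1$. For an ordered $j$-part shape $\by$, let $g_{\Gamma,\pi,t}(\by)$ be the average of
\[
g\big((1-t)\by+t\bz_\pi\big)
\]
over $\bz\in U_\Gamma$. The distribution of $\bz_\pi$ has a bounded density of compact support. Hence $g_{\Gamma,\pi,t}$ is continuous, and it tends to $g$ in $L^1$ as $t\to0$. If $\bu\in\overline{U_\Gamma}$ and $\bz\in U_\Gamma$, then $(1-t)\bu+t\bz\in U_\Gamma$. Averaging \eqref{ae} over $\bz$ therefore gives
\[
\sum_{\pi\in\Pi_\Gamma}g_{\Gamma,\pi,t}(\bu_\pi)\le\phi(\bu)\qquad\text{for all }\bu\in\overline{U_\Gamma}.
\]

On $j$-part shapes, let $G_t$ be the minimum of the finitely many functions $g_{\Gamma,\pi,t}$, taken also over all orderings of the argument. (If there is no such function, then $g$ vanishes on these shapes by (ii), and we put $G_t=0$.) Then $G_t$ is continuous and symmetric, and it too tends to $g$ in $L^1$. Take $G=G_t-t$ with $t$ small. The inequality \eqref{cell} is strict because, by (i), $\Pi_\Gamma$ contains the partition with one block.
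\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
Take $G$ from Lemma \ref{lem:regular}, and approximate it uniformly from below on $\cX_\eta$ by a step function $G'$ with rational values on rational polytopes. Then $H_{G'}$ is a sieve. Setting it to zero outside $\cC(\cR)\cup\{\bp\}$ does not change its transform on $\cR$, preserves the bound by $\phi$, and does not decrease its integral. With \eqref{weak}, this proves the first equality.

Let $\beta_N$ be the Riemann sum for $\beta$ in which $du_1\cdots du_{k-1}$ is replaced by $N^{1-k}$ times counting measure on the shapes with parts in $N^{-1}\mathbb Z$. By Cauchy's formula, a uniform permutation has cycle type $\lambda$ with probability $\beta_N(\{\lambda/N\})/N$. Describe any other distribution of cycle types by its density $a\ge0$ relative to this one. The quantity to be optimized is then $a(\bp)$. As a function of the cycle type divided by $N$, $F_\lambda$ is a positive multiple of $Z\one_{\{\lambda/N\}}$. So the constraints say exactly that
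\begin{equation}\label{discrete}
\int(a-1)H\,d\beta_N=0\qquad\text{whenever }MH=0\text{ on }\cR .
\end{equation}
The case $H=1$ says that the total probability is $1$.

For any sieve $H$, \eqref{discrete} gives $sa(\bp)\ge\int H\,d\beta_N$, which tends to $\int H\,d\beta$. Hence $\liminf L_{N,s}(\cR)\ge V_s(\cR)$. Conversely, let $\sigma\in C_c(\cR)$ with $\min f_\sigma>-1$, and define $f_{\sigma,N}$ by replacing the integrals in \eqref{fdef} by Riemann sums of mesh $1/N$. The discrete form of \eqref{adjoint} holds exactly, so $a=1+f_{\sigma,N}$ satisfies \eqref{discrete}. Also $f_{\sigma,N}-f_\sigma\to0$ uniformly, so $a\ge0$ for large $N$. Hence $\limsup L_{N,s}(\cR)\le V_s(\cR)$.
\end{proof}

\section{Constructions}\label{sec:constructions}

In this section we show that $C_s(P)\le V_s(\cR^*(P))$.

\subsection{From functions to sequences}
Ford and Maynard build their examples by taking $w_n$ to be a function of $\bv(n)$ \cite[Theorem 6.3]{FM}. We modify this slightly, in order to handle several smooth variables and to save a power of $x$.

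\begin{prop}\label{prop:construct}
Let $\sigma\in C_c(\cX)$. For large $x$ there is a real sequence $(w_n)$, supported on squarefree $n\sim x$, with the following properties.
\begin{itemize}
\item[(a)] Uniformly for squarefree $n\sim x$, we have $w_n=f_\sigma(\bv(n))+o(1)$. Moreover $w_n=0$ unless $\bv(n)$ is within $o(1)$ of $\cC(\supp\sigma)$.
\item[(b)] Let $(q,S,K)$ be a range, with $K$ compact, that covers no point of $\supp\sigma$. There is a $c>0$ such that
\[
\sum_{n_1,\dots,n_q}\alpha(n_1,\dots,n_q)\,w_{n_1\cdots n_q}\ll x^{1-c}
\]
uniformly for all $\alpha$ of the following kind: $|\alpha|\le1$; $\alpha$ is supported on tuples with $n_1\cdots n_q\sim x$ and $(\log n_i/\log x)_i$ within distance $c$ of $K$; and as a function of any one $n_i$ with $i\in S$, $\alpha$ is a multiple of the indicator function of an interval.
\end{itemize}
\end{prop}

\begin{proof}
By the prime number theorem in intervals $[y,y+y^\vartheta]$ with $\vartheta>\frac7{12}$ \cite{Huxley}, the interval $[j^3,(j+1)^3)$ contains $(1+o(1))j^2/\log j$ primes. Divide it into equal subintervals $J_p$, one for each of these primes, and write $\langle X\rangle=p$ when $X\in J_p$. Then
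\[
|J_p|=(1+o(1))\log p,\qquad\langle X\rangle=X(1+O(X^{-1/3})).
\]
Choose $\eta$ with $\supp\sigma\subset\cX_\eta$, and define
\[
W_n=\int_{x/4}^{2x}\int f_\sigma(\bu)\,\one\Big(n=\prod_i\langle Y^{u_i}\rangle\Big)\,d\beta(\bu)\,\frac{dY}{\log Y}.
\]
Let $w_n=W_n$ for squarefree $n\sim x$. In the variables $X_i=Y^{u_i}$ we have
\[
d\beta(\bu)\,\frac{dY}{\log Y}=\frac1{k!}\prod_{i=1}^k\frac{dX_i}{\log X_i}.
\]
Integrating over the boxes $J_{p_1}\times\dots\times J_{p_k}$ proves (a). It also shows that $W_n\ll1$, and that $W_n=0$ unless $P^-(n)\gg x^\eta$.

For (b), let $F(n)$ be the sum of $\alpha(n_1,\dots,n_q)$ over all ways of distributing the prime factors of $n$, listed with multiplicity, among the $q$ variables. There are $O(x^{1-\eta})$ non-squarefree $n$ with $W_n\ne0$, so the sum in (b) is $\sum_nW_nF(n)+O(x^{1-\eta})$. By \eqref{adjoint},
\[
\sum_nW_nF(n)=\int_{x/4}^{2x}\!\int\sigma(\bu)\sum_{A_1\sqcup\dots\sqcup A_q=[k]}\ \sum_{\pi_1,\dots,\pi_q}\mu(\pi_1)\cdots\mu(\pi_q)\,\alpha(n_1,\dots,n_q)\,d\bu\,\frac{dY}{\log Y}.
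\]
Here $\pi_i$ runs over the partitions of $A_i$ and, with $X_D=\prod_{j\in D}X_j$,
\[
n_i=\prod_{D\in\pi_i}\langle X_D\rangle=X_{A_i}(1+O(x^{-\eta/3})).
\]

In a non-zero term, $(u_{A_i})_i$ is within $2c$ of $K$. If $c$ is small, compactness and the hypothesis on $K$ show that $|A_i|\ge2$ for some $i\in S$. Fix such an $i$, and fix the partitions other than $\pi_i$. Then $\alpha$ restricts $n_i$ to an interval that depends only on the $X_j$ with $j\notin A_i$. Since $\sum_{\pi_i}\mu(\pi_i)=0$, the sum over $\pi_i$ vanishes unless $\log X_{A_i}$ is within $O(x^{-\eta/3})$ of the logarithm of an endpoint. In the variables $\log X_j$, this is a set of volume $O(x^{-\eta/3}(\log x)^{k-1})$, and the measure has density $O(x(\log x)^{-k})$. The total is therefore $O(x^{1-\eta/3})$.
\end{proof}

\subsection{Small prime factors}
When $\theta>0$, the region $\cR^*(P)$ may contain shapes with parts exceeding $1-\gamma$, and Proposition \ref{prop:construct} cannot use these directly. The next lemma lets us imitate them by shapes in $\cR(P)$ that have small parts.

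Condition \eqref{star} persists if we add new parts and alter the old ones without decreasing any $\min(u_i,c)$. We call this \emph{monotonicity}. Also, a shape whose parts are all less than $1-\gamma$ lies in $\cR(P)$ if it satisfies \eqref{star} for some $c$. Each $\bu\in\cR^*(P)$ satisfies \eqref{star} for some $c<1-\gamma$. Cutting every part that exceeds $c$ into one part equal to $c$ and several small parts, we see that
\begin{equation}\label{inside}
\cR^*(P)\subseteq\cC(\cR(P)).
\end{equation}

\begin{lem}\label{lem:dust}
Let $P\in\cQ$ with $\theta>0$, and let $K\subset\cR^*(P)$ be compact. There is an $\eta\in(0,\nu)$ with the following property. If $H$ is integrable and vanishes outside $\cX_\nu$, and $MH=0$ almost everywhere on $\cR(P)\cap\cX_\eta$, then $MH=0$ almost everywhere on $K$.
\end{lem}

\begin{proof}
Put $g=MH$, and let $\bfe_i$ denote the coordinate vectors. Suppose that $(\bz,\xi)$ is a shape with $\xi\le\nu$. Joining $\xi$ to a block $D$ multiplies $\mu(\pi)$ by $-|D|$, so
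\begin{equation}\label{relation}
g(\bz,\xi)+\sum_ig(\bz+\xi\bfe_i)=\sum_\pi\mu(\pi)H(\bz_\pi,\xi)=0 .
\end{equation}

Mark a set $S$ of $m$ coordinates of $\bz$, and extend $g$ linearly to formal sums of vectors. Let $A_\xi$ be the operator that sums over the ways of adding $\xi$ to a marked coordinate. Let $A'_\xi$ sum over the ways of adding $\xi$ to an unmarked coordinate or adjoining it as a new unmarked coordinate. Then \eqref{relation} reads $g(A_\xi\bz)=-g(A'_\xi\bz)$, and every $A_\xi$ commutes with every $A'_{\xi'}$. Now let $(\bz,\xi_1,\dots,\xi_m)$ be a shape with $\sum\xi_j\le\nu$. Picking out the injective maps $[m]\to S$ by M\"obius inversion gives
\begin{equation}\label{newton}
\sum_{\substack{\iota:[m]\to S\\ \text{bijective}}}g\Big(\bz+\sum_j\xi_j\bfe_{\iota(j)}\Big)
=\sum_\pi\mu(\pi)\,g\Big(\prod_{D\in\pi}A_{\xi_D}\,\bz\Big)
=\sum_\pi(-1)^{|\pi|}\mu(\pi)\,g\Big(\prod_{D\in\pi}A'_{\xi_D}\,\bz\Big),
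\end{equation}
where $\pi$ runs over the partitions of $[m]$.

Let $c=1-\gamma\le\frac12$. Choose $0<\delta<c/4$ so that every point of $K$ satisfies \eqref{star} with $c-\delta$ in place of $c$. Put
\[
\kappa=c\delta/2,\qquad\xi=\tfrac14c\min(\kappa,\nu),\qquad\eta=\xi/2 .
\]
Let $\cU\supseteq K$ be the open set of shapes in $\cX_\eta$ that satisfy \eqref{star} with $c-\delta$. We show that $g=0$ almost everywhere on $\cU$. Suppose not. Let $\Phi(\bu)=\sum u_i^2$, and let $\Phi_0$ be the infimum of $\Phi$ over the points of $\cU$ in the essential support of $g$. Choose such a point $\bu$ with $\Phi(\bu)<\Phi_0+\kappa\xi$. It has a part that is at least $c$, since otherwise it would lie in the open set $\cR(P)\cap\cX_\eta$.

At most $4/(3c)\le2/c-1$ parts of $\bu$ are $\ge c-\delta$. So $[c-\delta,c]$ contains an interval $(t,t+\kappa)$ in which $\bu$ has no part. Mark the set $S$ of coordinates with $u_i\ge t+\kappa$, and let $m=|S|$. Then $m\ge1$ and $(m+1)\xi\le\frac12\min(\kappa,\nu)$.

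Consider \eqref{newton} with every $\xi_j=\xi$ and with $\bz=\bu-\xi\sum_{i\in S}\bfe_i$. Each shape $\by$ on the right side is obtained from $\bu$ by removing $\xi$ from each marked part, and giving the total $m\xi$ to new parts or to parts of size at most $t$. The marked parts remain larger than $c-\delta$, so $\by\in\cU$ by monotonicity. Moreover,
\[
\Phi(\by)-\Phi(\bu)\le m\big(\xi^2-2\xi(t+\kappa)\big)+2tm\xi+m^2\xi^2\le-\kappa\xi .
\]
Thus $\Phi(\by)<\Phi_0$, and $g$ vanishes almost everywhere near $\by$.

Now let $(\bu',\bxi)$ vary near $(\bu,(\xi,\dots,\xi))$. Let $\bar\xi$ be the mean of the $\xi_j$, and take $\bz=\bu'-\bar\xi\sum_{i\in S}\bfe_i$. The shapes on the right of \eqref{newton} are coagulations of $(\bz,\bxi)$. Hence, for almost all $(\bu',\bxi)$,
\[
\sum_\iota g\Big(\bu'+\sum_j(\xi_j-\bar\xi)\bfe_{\iota(j)}\Big)=0 .
\]
Let $\bxi\to(\xi,\dots,\xi)$ through values for which this holds for almost all $\bu'$. Translation is continuous in $L^1$, so $m!\,g=0$ almost everywhere near $\bu$. This contradicts the choice of $\bu$.
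\end{proof}

\subsection{Proof that $C_s(P)\le V_s(\cR^*(P))$}\label{sec:upper}
Let $\sigma_0\in C_c(\cR^*(P))$ with $f_{\sigma_0}\ge-1$, and let $\delta>0$. We claim that there is a $\sigma\in C_c(\cR(P))$ with
\begin{equation}\label{goal}
\inf_{\cX_\nu}f_\sigma>-1,\qquad s(1+f_\sigma(\bp))<s(1+f_{\sigma_0}(\bp))+\delta .
\end{equation}
If $\cR^*(P)\subseteq\cR(P)$, we take a multiple of $\sigma_0$. Otherwise $\theta>0$. Take $\eta$ from Lemma \ref{lem:dust} with $K=\supp\sigma_0$, and let $U$ be the infimum in Lemma \ref{lem:L1} for $\cR=\cR(P)\cap\cX_\eta$. If $U$ is finite, the function $H$ of that lemma has $MH=0$ almost everywhere on $K$, so $U\le s(1+f_{\sigma_0}(\bp))$ by \eqref{weak}. This bound is trivial if $U=-\infty$. A slight rescaling now gives \eqref{goal}.

Take $(w_n)$ from Proposition \ref{prop:construct}. For $n\sim x$, put $b_n=1$ if $P^-(n)\ge n^\nu$, and $b_n=1+\max|f_\sigma|$ otherwise. Then $a_n=b_n+w_n$ is bounded, and it is non-negative for large $x$. Conditions (b.1) and (b.2) involve only integers with $b_n=1$, so these conditions and (w) hold with $\varpi=2$.

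The proper non-empty subsums of points of $\supp\sigma$ stay a positive distance from $[\theta,\theta+\nu]$. By part (a) of the proposition, $w_n=0$ whenever $n$ has a divisor in $((x/2)^\theta,x^{\theta+\nu}]$, and \eqref{II} follows. The range $(2,\{2\},\{t_1\le\gamma\})$ covers no point of $\cR(P)$. So part (b) and the divisor bound give \eqref{I} with a power saving. Finally,
\[
\sum_pa_p=(1+f_\sigma(\bp)+o(1))\sum_pb_p ,
\]
which proves that $C_s(P)\le V_s(\cR^*(P))$. If $\cR^*(P)\subseteq\cR(P)$, then $\min f_\sigma>-1$ on all of $\cX$, and we may take $b_n=1$ for all $n\sim x$. \qed

\section{Sieving}\label{sec:sieving}

In this section we show that $C_s(P)\ge V_s(\cR^*(P))$. Let $H$ be a sieve for a polyhedral region $\cR\subseteq\cX_\eta$, and let $g=MH$. For $P^-(n)>n^\eta$ define
\begin{equation}\label{Htilde}
\widetilde H(n)=\sum_k\frac1{k!}\sum_{\substack{n=n_1\cdots n_k\\ n_i>1}}g\Big(\frac{\log n_1}{\log n},\dots,\frac{\log n_k}{\log n}\Big),
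\end{equation}
and put $\widetilde H(n)=0$ otherwise. The sequence $(a_n)$ may concentrate on non-squarefree integers, so we need the sign of $\widetilde H$ there as well.

\begin{lem}\label{lem:sign}
The function $\widetilde H$ is bounded. It equals $H(\bv(n))$ if $n$ is squarefree, and $\widetilde H(n)\le0$ unless $n$ is a prime or a prime power.
\end{lem}

\begin{proof}
Let $n=p_1\cdots p_r$ with $P^-(n)>n^\eta$, and let $\mathcal G$ be the group of permutations of $[r]$ that preserve $i\mapsto p_i$. The factorizations in \eqref{Htilde} correspond to the $\mathcal G$-orbits of surjections $[r]\to[k]$, and the summand is constant on each orbit. A surjection is fixed by an element of $\mathcal G$ exactly when it is constant on the cycles of that element. By Burnside's lemma, $\widetilde H(n)$ is the average over $\mathcal G$ of $Zg(\bv(n)_\pi)=H(\bv(n)_\pi)$, where $\pi$ is the partition into cycles. If $n$ has two distinct prime factors, then $\bv(n)_\pi\ne\bp$. All three claims follow.
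\end{proof}

The next proposition is a version in several variables of Harman's fundamental theorem \cite[Chapter 3]{Harman}.

\begin{prop}\label{prop:evaluate}
Let $P\in\cQ$, and let $T\subseteq\cX_\nu\setminus\cR^*(P)$ be a polytope of $k$-part shapes. There is a constant $A$, depending on $P$ and $T$, such that \eqref{I} and \eqref{II} with $B\ge A$ imply
\[
\sum_{\substack{n=n_1\cdots n_k\sim x,\ P^-(n)>n^\nu\\ (\log n_i/\log n)_i\in T}}w_n\ll\frac{x}{(\log x)^{B-A}}.
\]
\end{prop}

\begin{proof}
Detect each condition $P^-(n_i)>n^\nu$ by summing $\mu(d_i)$ over the factorizations $n_i=d_i\ell_i$ with $P^+(d_i)\le n^\nu$. We split $d_i$ as in \cite[\S7]{FM}: list its primes in decreasing order, and end a factor as soon as it exceeds $L=(x/2)^{\nu/2}$. This gives $d_i=e_{i,1}\cdots e_{i,J}$ with $J=\lceil3/\nu\rceil+1$, the unused factors being $1$. With the convention $P^\pm(1)=1$, the tuples that arise are exactly the tuples of squarefree integers such that $e_{i,j}/P^-(e_{i,j})\le L$ for all $j$ and, for $j<J$,
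\[
e_{i,j+1}=1\qquad\text{or}\qquad e_{i,j}>L\ \text{ and }\ P^-(e_{i,j})>P^+(e_{i,j+1}).
\]
Each $e_{i,j}$ is a prime or is at most $L^2$, so $e_{i,j}\le n^\nu$.

Call a condition \emph{linear} if it is a linear inequality in the numbers $\log\ell_i$, $\log e_{i,j}$ and $\log P^\pm(e_{i,j})$, with a constant term that may depend on $x$. Our sum has become $\sum w_n\prod\mu(e_{i,j})$, over the tuples $(\ell_i,e_{i,j})$ that satisfy a Boolean combination of $O(1)$ linear conditions. We claim that each tuple satisfies one of the following:
\begin{itemize}
\item[(1)] $\ell_i\ge n^{1-\gamma}$ for some $i$;
\item[(2)] some product $m>1$ of the variables satisfies $n^\theta\le m\le n^{\theta+\nu}$.
\end{itemize}

Suppose that (1) fails, and put $u_i=\log n_i/\log n$. If $\theta=0$, then some $u_i\ge1-\gamma$, because $\bu\notin\cR^*(P)$. So some $e_{i,j}>1$, and this gives (2). If $\theta>0$, choose $I$ for which \eqref{star} fails. Since $\ell_i\le n^{\min(u_i,1-\gamma)}$, we have
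\[
\prod_{i\in I}\ell_i\le n^{\theta+\nu},\qquad\prod_{i\in I}\ell_i\cdot\prod_{i,j}e_{i,j}=n\Big/\prod_{i\notin I}\ell_i\ge n^\theta .
\]
Start with the first product and multiply by the $e_{i,j}$ one at a time. The first value that is at least $n^\theta$ is at most $n^{\theta+\nu}$. This proves the claim.

Split the sum according to the truth values of all the linear conditions, including those in (1) and (2). We obtain $O(1)$ sums. Each is defined by a conjunction of linear conditions, and in each a fixed instance of (1) or (2) holds.

In case (1), fix all the variables except $\ell_i$. Their product $m$ is at most $x^\gamma$ and arises in at most $\tau(m)^{O(1)}$ ways, and $\ell_i$ runs over an interval. So \eqref{I} applies.

In case (2), we have $(x/2)^\theta<m\le x^{\theta+\nu}$, and we retain this restriction. Each linear condition compares a function of the variables in $m$ with a function of the other variables. These two functions take $R\le x^{O(1)}$ values in all. Replacing the values by their ranks $r,r'\in[R]$ does not affect the comparison, and
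\[
\one(r<r')=\int_0^1e^{2\pi i(r'-r)t}\sum_{h=1}^Re^{-2\pi iht}\,dt .
\]
For $r\le r'$ we include $h=0$. The sum over $h$ has $L^1$ norm $O(\log x)$. (This is the classical bound for triangular truncation \cite{KP}.) After $O(1)$ such steps we have a bilinear sum in $m$ and $n/m$ with coefficients bounded by $\tau^{O(1)}$, and \eqref{II} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $H$ be a sieve for $\cR^*(P)$, with $\eta=\nu$, that vanishes outside $\cC(\cR^*(P))\cup\{\bp\}$. Take a pair in $\Psi(P;B,\varpi,x)$. Implied constants may depend on $H$ and $P$. Since $H\le\phi$, Lemma \ref{lem:sign} gives
\[
s\sum_pa_p\ge\sum_{\mu^2(n)=1}a_nH(\bv(n))\ge\sum_nb_nH(\bv(n))+\sum_nw_n\widetilde H(n)-\sum_{\mu(n)=0}w_n\widetilde H(n).
\]

By \eqref{inside} and (b.2), the first sum on the right is $(\int H\,d\beta+O(1/B))\sum_pb_p$. On $\cX_\nu$, the function $g$ is a step function that vanishes on $\cR^*(P)$. So the second sum is $O(x(\log x)^{O(1)-B})$ by Proposition \ref{prop:evaluate}.

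In the third sum, the prime powers $p^e$ contribute $O(x(\log x)^{-B})$. This follows from \eqref{I} with $m=p\le x^{1/2}$ and intervals containing one integer. There are $O(x^{1-\nu})$ other non-zero terms. For these $\widetilde H(n)\le0$ and $w_n\ge-x^{\nu/10}$, so their sum is bounded above by $O(x^{1-9\nu/10})$.

Using (b.1) and taking $B$ large, we obtain $C_s(P)\ge\int H\,d\beta$. Theorem \ref{thm:duality} and Section \ref{sec:upper} now give
\begin{equation}\label{formula}
C_s(P)=V_s(\cR^*(P))=\lim_{N\to\infty}L_{N,s}(\cR^*(P)).
\end{equation}
This proves Theorem \ref{thm:main}. The sequences of Section \ref{sec:upper} give Theorem \ref{thm:extremal}(a). \qed

\subsection{Proof of Theorem \ref{thm:extremal}(b)}
If $\gamma=1-\theta$ and $u_1\ge\theta$, then \eqref{star} fails for $I=\{1\}$. So in both cases of the theorem $\cR^*(P)=\cR(P)\cap\cX_\nu$, and Section \ref{sec:upper} allows $b_n=1$.

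Assume that $\cR(P)\ne\emptyset$, which implies $\nu<1-\gamma$. In both cases the set $\mathcal G_2$ of \cite[\S7]{FM} is empty, as noted in \cite[\S\S7--8]{FM}. Their Theorem 7.3 therefore admits every symmetric step function $g_0$ with $g_0(\varnothing)=1$ that is supported on the subvectors of elements of $\cC(\cR(P))$ with parts $\ge\nu$ and sum $\le\gamma$. Put $(\one\star g_0)(\bu)=\sum_{I\subseteq[k]}g_0((u_i)_{i\in I})$. If $s(\one\star g_0)\le\phi$ on the set of shapes in $\cC(\cR(P))$ with parts $\ge\nu$, their bound for $C_s(P)$ is the $\beta$-integral of $s(\one\star g_0)$ over this set.

Let $H$ be a nearly optimal sieve from Theorem \ref{thm:duality}, and let $g=MH$. If $s=1$, we may assume that $\int H\,d\beta>0$. Dividing by $|H(\bp)|$ then does not decrease the integral, for either sign, so we may assume that $H(\bp)=s$. Let $m(\bu)$ be the number of parts of $\bu$ that are at least $1-\gamma$. For a subvector $\by$ as above, with parts $>\nu$ and sum $y$, put
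\[
g_0(\by)=s\sum_\pi\frac{g(\by_\pi,1-y)}{m(\by_\pi,1-y)} .
\]
A shape in $\cC(\cR(P))\cap\cX_\nu$ with $m=0$ lies in $\cR^*(P)$, where $g$ vanishes. Therefore $s(\one\star g_0)=Zg=H$ on $\cC(\cR(P))\cap\cX_\nu$, and $g_0(\varnothing)=1$. The shapes with a part equal to $\nu$ form a null set. If any occur, we obtain the required sign on them by making $sg_0$ very negative at the one-part vector $(\nu)$, and zero at the other subvectors with such a part. Their bound is then $\int H\,d\beta$, and \eqref{formula} completes the proof. \qed

\begin{rmk}
Ford and Maynard \cite[\S7]{FM} single out the family $\theta=2\delta$, $\nu=\frac12-3\delta$, $\frac12<\gamma<\frac12+\delta$, with $0<\delta<\frac1{10}$, as one for which their sieve gives no lower bound. Here $\cR^*(P)=\{(u,1-u):|u-\frac12|<\delta\}$ and $f_\sigma(\bp)=-\int_{\cR^*(P)}f_\sigma\,d\beta$. So \eqref{formula} gives
\[
C^-(P)=0,\qquad C^+(P)=1+\log\frac{1+2\delta}{1-2\delta}.
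\]
As they anticipated, any lower bound in this family needs further hypotheses on $(b_n)$. Corollary \ref{cor:one} treats the strongest such hypothesis, $b_n=1$.
\end{rmk}

\section{Continuity and computability}\label{sec:continuity}

\subsection{Proof of Theorem \ref{thm:continuity}}
We treat $\theta=0$ and $\theta>0$ separately. In each case, for $k<1/\nu_0$, the region $\cR^*(P)$ has a fixed list of defining systems that are linear in $(\bu,P)$ with integer coefficients. Use the notation of Lemma \ref{lem:regular} with $\eta=\nu$. The sets $\Pi_\Gamma$ do not depend on $P$. Each set $\{P:U_\Gamma(P)\ne\emptyset\}$ is a projection of a rational polytope, and so is itself one. Partition the parameters into rational polytopes on each of which the collection of $\Gamma$ with $U_\Gamma(P)\neq\emptyset$ is constant. Let $P_j\to P$ within one of these.

A compact subset of $\cR^*(P)$ lies in $\cR^*(P_j)$ for large $j$. By \eqref{formula}, it follows that $\limsup C_s(P_j)\le C_s(P)$.

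A limit of points $\bu_j\in U_\Gamma(P_j)$ satisfies the non-strict forms of the inequalities defining $U_\Gamma(P)$. That set is non-empty by our choice of partition, so the limit lies in its closure. Take $G$ from Lemma \ref{lem:regular} for $\cR^*(P)$. By compactness, \eqref{cell} holds on every $U_\Gamma(P_j)$ for large $j$. So the function $H_{G,j}$ formed from $G$ and $P_j$ is at most $\phi$, and \eqref{weak} gives $C_s(P_j)\ge\int H_{G,j}\,d\beta$.

The same observation shows that the indicator function of $U_\Gamma(P_j)$ tends to that of $U_\Gamma(P)$ outside the boundary of $U_\Gamma(P)$. Hence $H_{G,j}\to H_G$ boundedly and almost everywhere, and $\liminf C_s(P_j)\ge C_s(P)-\delta$. Since $\delta$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:compute}}
Let $P$ be rational. Enumerate the step functions $H$ with rational values on rational polytopes. Whether $H$ is a sieve for $\cR^*(P)$ is decided by finitely many systems of rational linear inequalities, and $\int H\,d\beta$ is computable. By the proof of Theorem \ref{thm:duality}, this gives lower bounds that approach $C_s(P)$.

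Next, enumerate the rational piecewise linear functions $\sigma\in C_c(\cR^*(P))$. They approximate any element of $C_c(\cR^*(P))$ uniformly. For each of them, $f_\sigma$ is computable and has a computable Lipschitz constant. So the inequality $\min f_\sigma>-1$, if true, can be verified in finite time. This gives upper bounds that approach $C_s(P)$. We run both searches until the bounds differ by at most $\eps$.

Now let $P=(\frac12,0,\nu)$ with $\nu$ rational. We have $\nu^*\le\frac13$, since $\cR^*(P)$ is empty for $\nu\ge\frac13$. If $\nu>\nu^*$, the first search finds a sieve with positive integral for $s=1$, which certifies that $\nu\ge\nu^*$. We claim that if $\nu<\nu^*$, there is a $\sigma\in C_c(\cR^*(P))$ with
\begin{equation}\label{certificate}
f_\sigma(\bp)<-1,\qquad\min_{\bu\ne\bp}f_\sigma(\bu)>-1 .
\end{equation}
These strict inequalities survive approximation, so a search will find such a $\sigma$. After rescaling, it shows that $C^-(P)=0$, which certifies that $\nu\le\nu^*$.

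To prove the claim, choose $\nu<\xi<\nu'<\nu^*$. Let $\sigma_1\le0$ be a small non-zero continuous function supported near the shape $(\xi,\frac{1-\xi}2,\frac{1-\xi}2)\in\cR^*(P)$. By \eqref{fdef}, we have $f_{\sigma_1}(\bp)<0$, and $f_{\sigma_1}\ge0$ on two-part shapes. On all other shapes $f_{\sigma_1}\ge-\frac12$, and it vanishes on those in $\cX_{\nu'}$. Since $C^-(\frac12,0,\nu')=0$, there is a $\sigma_2\in C_c(\cR^*(\frac12,0,\nu'))$ with $\min f_{\sigma_2}>-1$ and $1+f_{\sigma_2}(\bp)<|f_{\sigma_1}(\bp)|$. As $f_{\sigma_2}$ vanishes outside $\cX_{\nu'}$, the sum $\sigma_1+\sigma_2$ satisfies \eqref{certificate}.

Given a rational interval containing $\nu^*$, search for both kinds of certificate at its two points of trisection. One of these points differs from $\nu^*$, so some search ends and removes at least a third of the interval. Repeating this computes $\nu^*$. \qed

\section{General arithmetic information}\label{sec:general}

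We use the fundamental lemma of sieve theory in the following form \cite[Theorem 19.1]{Kouk}. For $z\ge2$ and all sufficiently large $r$, there are weights $|\lambda^\pm_d|\le1$, supported on $d\le z^r$, such that $\rho^\pm(n)=\sum_{d\mid n}\lambda_d^\pm$ satisfy
\begin{equation}\label{FL}
\rho^-(n)\le\one(P^-(n)>z)\le\rho^+(n),\qquad\sum_d\frac{\lambda_d^\pm}d=(1+O(r^{-r/2}))\prod_{p\le z}\Big(1-\frac1p\Big).
\end{equation}

\begin{lem}\label{lem:norm}
For integrable $H$, we have $\int_{\cX_\eta}Z|MH|\,d\beta\le e^{3/\eta}\int_{\cX_\eta}|H|\,d\beta$.
\end{lem}

\begin{proof}
We have $Z|MH|(\bz)\le\sum_\pi|H(\bz_\pi)|\prod_{D\in\pi}c(|D|)$, where $c(j)$ is the sum of $(|\pi'|-1)!$ over the partitions $\pi'$ of $[j]$. This is at most the number of ordered partitions of $[j]$, so $c(j)\le2^{j-1}j!$. Apply \eqref{count} with $F(\bz)=\one_{\cX_\eta}(\bz)/\prod z_i$. A part $u_i$ contributes a factor of at most
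\[
\sum_{j\ge1}\frac{2^{j-1}}{\eta^{j}}\cdot\frac{u_i^{j-1}}{(j-1)!}=\frac{e^{2u_i/\eta}}\eta\le\frac{e^{3u_i/\eta}}{u_i}.
\]
Multiplying over $i$ gives the result.
\end{proof}

Fix a core $\cK$ and a family $(a_n)$ that satisfies $\cI$. Choose $0<\eps<1$ so that, for each range $(q,S,K)$ of $\cK$, the points of $\Delta_q$ within $2q\eps$ of $K$ in the maximum norm lie in the corresponding $T$. Let $\eta>0$ be small in terms of $\eps$, and put
\[
z=x^\eta,\qquad r=\eps/(4\eta),\qquad\delta=r^{-r/2},\qquad\rho(n)=\one(P^-(n)>z).
\]
For a function $\psi$ on ordered $k$-part shapes, define
\[
\Sigma(a,\psi)=\frac{2\log x}x\sum_{\substack{n=n_1\cdots n_k\sim x\\ n_i>1}}a_n\,\psi\Big(\frac{\log n_1}{\log n},\dots,\frac{\log n_k}{\log n}\Big)\prod_{i=1}^k\rho(n_i).
\]

\begin{lem}\label{lem:local}
Let $E\subseteq\cX_\eta$ be a polytope of $\ell^1$-diameter at most $\eps/8$ that contains a shape $\bu$ covered by $\cK$. Then, as $x\to\infty$,
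\[
|\Sigma(a,\one_E)-\Sigma(1,\one_E)|\le C\delta\,\Sigma(1,\one_E)+o(1),
\]
where $C$ depends only on $\cI$.
\end{lem}

\begin{proof}
There are smooth functions $0\le\psi^-\le\one_E\le\psi^+$, supported within $\ell^1$-distance $\eps/4$ of $\bu$, whose difference has arbitrarily small integral. By the prime number theorem, $\Sigma(1,\psi^+-\psi^-)$ is then small. Since $a_n\ge0$, it suffices to prove the estimate for such a smooth $\psi\ge0$.

Distribute the parts of $\bu$ into groups according to a range $(q,S,K)$ that covers it. Let $J$ be the set of $j$ such that $u_j>\eps$ and $u_j$ is in a group indexed by $S$. Then $|J|<q$. As in the vector sieve \cite{BF}, the product $\prod_{j\in J}\rho(n_j)$ lies between
\[
R^+=\prod_{j\in J}\rho^+(n_j)\qquad\text{and}\qquad R^-=R^+-\sum_{j\in J}(\rho^+-\rho^-)(n_j)\prod_{i\in J\setminus\{j\}}\rho^+(n_i).
\]
Let $\Sigma^\pm$ denote $\Sigma$ with this product replaced by $R^\pm$. Then $\Sigma^-\le\Sigma\le\Sigma^+$ for both of the sequences $a$ and $1$.

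We first show that $\Sigma^\pm(a-1,\psi)=o(1)$. Expanding $\rho^\pm$ gives $n_j=d_j\ell_j$ for $j\in J$, with $d_j\le x^{\eps/4}$. Keep $\ell_j$ in the group of $u_j$. Move the $d_j$, and the remaining $n_j$ from groups indexed by $S$, into one group not indexed by $S$. Each smooth variable is now some $\ell_j$ or is equal to $1$, and the vector of logarithmic sizes of the groups is within $(q+\frac14)\eps+o(1)$ of $K$. Split the $q$ variables into dyadic ranges, and discard the ranges that do not contribute.

Extend $\psi$ to a smooth compactly supported function on $\RR^k$ that is homogeneous of degree zero near the hyperplane of shapes. We may then replace $\log n$ by $\log x$ in its argument. Fourier inversion replaces $\psi$ by factors $n_j^{it_j/\log x}$, with a weight that decays rapidly in $\mathbf t$. Partial summation removes these factors from the $\ell_j$, at a cost that is polynomial in $\mathbf t$. The sums that remain have the form \eqref{III}, and so $\Sigma^\pm(a-1,\psi)=o(1)$.

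It remains to bound $\Sigma^+(1,\psi)-\Sigma^-(1,\psi)$. Let $j\in J$, and fix the variables other than $n_j$. The weight $\psi$, restricted to $n\sim x$, is a non-negative function $W(n_j)$ of bounded variation. By \eqref{FL}, each of the functions $\rho'=\rho^-,\rho,\rho^+$ satisfies
\[
\sum_{n_j}W(n_j)\rho'(n_j)=(1+O(\delta))\prod_{p\le z}\Big(1-\frac1p\Big)\sum_{n_j}W(n_j)+O_\psi(x^{\eps/4}).
\]
Since $n_j\ge n^{3\eps/4}$ on the support of $\psi$, the last error sums to $O(x^{1-\eps/2+o(1)})$ over the other variables. Thus we may replace $(\rho^+-\rho^-)(n_j)$ by $O(\delta)\rho(n_j)$, and then each $\rho^+(n_i)$ in turn by $O(1)\rho(n_i)$. This gives $\Sigma^+(1,\psi)-\Sigma^-(1,\psi)\le C\delta\,\Sigma(1,\psi)+o(1)$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
By Theorem \ref{thm:duality}, there is a sieve $H$ for $\cR=\cR(\cK)\cap\cX_\eta$ with
\[
\int H\,d\beta\ge V_s(\cR)-\eta\ge V_s(\cR(\cK))-\eta .
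\]
Since $H\le\one_{\{\bp\}}$, \eqref{finite} gives $\int|H|\,d\beta\le2-\int H\,d\beta\ll e^{1/\eta}$. Partition the subset of $\cX_\eta$ where $g=MH$ is non-zero into small polytopes on which $g$ is constant. Lemma \ref{lem:local} applies to each of them. We sum the results, using \eqref{pnt} and Lemma \ref{lem:norm}. In the sums with $a=1$, the non-squarefree $n$ and those with $n^\eta<P^-(n)\le x^\eta$ contribute $o(1)$. We obtain
\[
\frac{2\log x}x\sum_na_n\rho(n)\widetilde H(n)\ge\int H\,d\beta-O(\delta e^{4/\eta})-o(1).
\]
By Lemma \ref{lem:sign} and the hypothesis on prime powers, the left side is at most $\frac{2\log x}x\,s\sum_pa_p+o(1)$. With $\eps$ fixed,
\[
\delta e^{4/\eta}=\exp\Big(\frac4\eta-\frac\eps{8\eta}\log\frac\eps{4\eta}\Big)\to0\qquad(\eta\to0).
\]
Hence $c_s(\cI)\ge V$, where $V=\sup_\cK V_s(\cR(\cK))$.

For the converse, choose cores $\cK_1\subseteq\cK_2\subseteq\cdots$ that eventually contain every compact subset of each $T$. Choose $\sigma_j\in C_c(\cR(\cK_j))$ with
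\[
\min f_{\sigma_j}>-1,\qquad s(1+f_{\sigma_j}(\bp))\le\max(V,-j)+1/j .
\]
Apply Proposition \ref{prop:construct} to $\sigma_j$ at a value $x=x_j\ge j$, and put $a_n=1+w_n$. If $x_j$ is large enough, then $a_n\ge0$, every $w_p$ with $p\sim x$ is within $1/j$ of $f_{\sigma_j}(\bp)$, and the sums \eqref{III} for $\cK_j$ with $B=j$ are at most $x/(\log x)^j$ in absolute value. Also $a_n=1$ on proper prime powers. This family satisfies $\cI$, so $c_s(\cI)\le V$.

For the last two assertions, note that $V_s(\emptyset)=s$. If $\sigma$ is supported on $k$-part shapes, then \eqref{fdef} gives $f_\sigma(\bp)=(-1)^{k-1}(k-1)!\int\sigma\,d\bu$. So $V_s(\cR)<s$ for every non-empty open set $\cR$. The shapes left uncovered by the closures of the sets $T$ form an open set that lies in every $\cR(\cK)$, and the assertions follow. \qed

\subsection{Proof of Corollary \ref{cor:one}}
The construction in Section \ref{sec:upper}, applied to $\sigma\in C_c(\cR(P))$ with $\min f_\sigma>-1$ and with $b_n=1$, gives $D_s(P)\le V_s(\cR(P))$.

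Conversely, let $C>D_s(P)$. Then there is a family with $b_n=1$ and $s\sum_pa_p<C\sum_pb_p$ that satisfies \eqref{I} and \eqref{II} with $B$ and $x$ tending to infinity. As in the proof of Theorem \ref{thm:main}, \eqref{I} shows that proper prime powers are negligible. So the family satisfies the list $\cI$ consisting of
\[
(2,\{2\},\{t_1<\gamma\})\qquad\text{and}\qquad(2,\emptyset,\{\theta<t_1<\theta+\nu\}).
\]
Since $\cR(P_\eps)=\cR(\cK)$ for a core $\cK$ of this list, Theorem \ref{thm:general} gives $C\ge V_s(\cR(P_\eps))$. This proves the first claim. Applying it to $P_{-\eps}$ gives $D_s(P)\le L_s(\cR(P))\le D_s(P_{-\eps})$, and the second claim follows. \qed

\end{document}
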